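\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sH}{{\mathscr H}}
\newcommand{\sW}{{\mathscr W}}
\newcommand{\sY}{{\mathsf Y}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ff}{{\mathbf f}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\per}{{\mathrm{per}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
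\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{Th}{Theorem}
\newtheorem{lm}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remarks}[lm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[The local monodromy theorem for quasi-lisse vertex algebras]{The local monodromy theorem for quasi-lisse vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a quasi-lisse vertex operator superalgebra and let $M$ be a positive energy $V$-module, possibly twisted by an automorphism of finite order. We prove that the lowest conformal weight of $M$ is a rational number. This was known for ordinary modules (\cite{am}, \cite{rr}), by an argument that uses their characters. In general the graded pieces of $M$ have infinite dimension and there is no character. For simple $M$ we replace the dimensions by Goldie ranks and show that the resulting $q$-series satisfies a monic modular differential equation of weight $-d$, where $2d$ is the Gelfand-Kirillov dimension of the corresponding primitive quotient of Zhu's algebra. This extends the theorem of Arakawa and Kawasetsu (\cite{ak}), which concerns the case $d=0$. The series is realized as a torus one-point function, with the noncommutative residue in place of the trace, and the rationality follows by computing a $p$-curvature. As an application, the levels of the affine subalgebras of $V$ and the highest weights of its modules are rational. The question about the levels was left open by Rastelli and Rayhaun (\cite{rr}).
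\end{abstract}

\maketitle

\section{Introduction}
The central charge and the conformal weights of a rational conformal field theory are rational numbers (\cite{am}). One can read this as a local monodromy theorem: the operator $e^{2\pi i L_0}$, which represents a Dehn twist, is quasi-unipotent. For lisse ($C_2$-cofinite) vertex algebras the statement is proven in \cite{dlm} and \cite{mi}. Many algebras of current interest are only quasi-lisse. These include the affine and $W$-algebras at admissible level and, conjecturally, all vertex algebras of four-dimensional superconformal theories (\cite{br}). For them, rationality is known in general only for {\it ordinary} modules, whose graded pieces have finite dimension (\cite{rr}). The other modules cannot be ignored: already for $\widehat{\mathfrak{sl}}_2$ they are the ones on which the modular group and the Verlinde formula are built (\cite{cr}).

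In this paper we prove the rationality for all modules (Theorem \ref{ratth}). To do so we attach to every simple module a substitute for its character and show that it is modular (Theorem \ref{modth}).

\subsection{Quasi-lisse vertex algebras.}\label{defs}
Throughout, $V=\bigoplus_{\Delta\in\frac12\bZ_{\geq0}}V_\Delta$ is a vertex operator superalgebra over $\bC$ with $V_0=\bC\one$, $\dim V_\Delta<\infty$, conformal vector $\omega$ and central charge $c$. It need not be simple, and no relation between parity and weight is imposed. Let $R=V/C_2(V)$ be its Poisson superalgebra. We assume that $V$ is {\it quasi-lisse} (\cite{ak}): $R$ is finitely generated and $\Spec R_{\mathrm{red}}$ has finitely many symplectic leaves.

Fix an automorphism $g$ of $V$ of finite order. Vectors are tacitly assumed to be homogeneous for the weight, the parity $|\cdot|$ and $g$. On a $g$-twisted module the field of $a\in V_\Delta$ has the form
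$$Y(a,z)=\sum_{j\in r(a)+\bZ}a_jz^{-j-\Delta},$$
where $r(a)\in(0,1]$ depends only on $a$. Call $a$ {\it periodic} if it is even and $r(a)=1$. Let $N$ be the least positive integer which is a common denominator of all $r(a)$ and which is even if $V$ has odd vectors.\footnote{If $V$ is even and $\bZ$-graded and $g=1$, then $N=1$ and all vectors are periodic. The reader may prefer to keep this case in mind.} A {\it positive energy module of lowest weight $h\in\bC$} is a $\bZ/2$-graded weak $g$-twisted module
$$M=\bigoplus_{n\in\frac1N\bZ_{\geq0}}M_n,\qquad M_0\neq0,\qquad L_0|_{M_n}=h+n.$$
No finiteness condition is imposed on $M_n$. Changing the parity if necessary, we assume that the even part $M_0^{\bar0}$ of $M_0$ is not zero.

\subsection{The Goldie character.}\label{goldie}
Let $U_n\subset\Hom(M_0^{\bar0},M_n)$ be the span of all products of modes $a^1_{j_1}\cdots a^s_{j_s}$ with $j_1+\dots+j_s=-n$. The even part $B\subset\End(M_0^{\bar0})$ of $U_0$ is an algebra, the image of the even part of Zhu's algebra. The sum $U=\bigoplus U_n$ is a positive energy module of lowest weight $h$ with a commuting right action of $B$. We will see that $B$ is Noetherian and that each $U_n$ is finitely generated over it.

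Suppose that $M$ is simple. Then $B$ is primitive, and so it has a simple Artinian ring of fractions $\Frac B$. Put
$$\rk M_n=\text{length of the right $\Frac B$-module }U_n\otimes_B\Frac B,$$
$$\chi_M(q)=\sum_n\rk M_n\cdot q^{n+h-c/24}.$$
We call $\chi_M$ the {\it Goldie character} of $M$. If $M$ is ordinary, then $U_n=\Hom(M_0^{\bar0},M_n)$ and $\rk M_n=\dim M_n$, so $\chi_M$ is the usual character.

Let $A=\bigoplus A_k$ be the ring of holomorphic modular forms for $\Gamma(N)$, and let $\vartheta$ be the Serre derivative, equal to $q\frac{d}{dq}-\frac k{12}E_2$ in weight $k$. A {\it monic modular differential equation of weight $k$} is an equation
\begin{equation}\label{mlde}
\vartheta^\ell\chi+\sum_{i<\ell}\gamma_i\,\vartheta^i\chi=0,\qquad\gamma_i\in A_{2\ell-2i},
\end{equation}
in which $\chi$ is given the weight $k$. It has a regular singularity at $q=0$. Hence a formal solution converges on the upper half plane, and its translates under the weight $k$ action of $\Gamma(N)$ span a space of dimension at most $\ell$.

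\subsection{Statement of the main results.}
\begin{Th}\label{ratth}
The lowest weight of every positive energy module over a quasi-lisse vertex operator superalgebra is a rational number.
\end{Th}
In \S\ref{qu} we deduce a version for modules on which $L_0$ is not assumed to be diagonalizable.
\begin{Th}\label{modth}
Let $M$ be a simple positive energy module and let $2d$ be the Gelfand-Kirillov dimension of $B$. Then $d$ is an integer and $\chi_M$ satisfies a monic modular differential equation of weight $-d$.
\end{Th}
\begin{remarks}
\begin{enumerate}[(a)]
\item The ordinary modules are those with $d=0$. For them Theorem \ref{modth} is due to Arakawa and Kawasetsu (\cite{ak}, \S5), following Zhu (\cite{zhu}); twisted versions are in \cite{lly}. Rastelli and Rayhaun (\cite{rr}) deduced from it the rationality of $c$ and of the weights of simple ordinary modules. To our knowledge, for $d>0$ neither theorem was known outside of families whose modules have been described explicitly.
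\item Let $V$ be the $\beta\gamma$-system with generators of weight $\frac12$, and let $g$ change their signs. For any simple $M$ the ring $B$ is the Weyl algebra, so $d=1$, and $\chi_M=\eta^{-2}$. The string functions of relaxed $\widehat{\mathfrak{sl}}_2$-modules at admissible level, predicted in \cite{cr} and computed in \cite{kr}, are Virasoro minimal characters divided by $\eta^2$. They also have weight $-1$. Some cases of higher rank are treated in \cite{kaw}.
\item Another way to handle infinite-dimensional graded pieces is to insert the zero mode of a current into the trace. Modularity of such traces is proven in \cite{avel} under additional finiteness and semisimplicity hypotheses. Our results do not require $V$ to contain any currents.
\end{enumerate}
\end{remarks}

\subsection{An application: levels and highest weights.}
The rationality conjecture of \cite{rr} concerns the central charges $a$, $c$ and $k$ of a four-dimensional $\mathcal N=2$ superconformal theory. The case of the flavor central charge $k$ is left open there. Up to the factor $-2$, it is the level of an affine subalgebra of the associated vertex algebra.
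\begin{Th}\label{levth}
Let $J\in V_1$ be an even vector such that $L_1J=0$ and $J_0$ is diagonalizable on $V$ with integer eigenvalues. Write $J_1J=\kappa\one$.
\begin{enumerate}[(a)]
\item The number $\kappa$ is rational. In particular, every simple Lie algebra contained in the even part of $V_1$ has rational level.
\item Let $M$ be an untwisted positive energy module. Suppose that $J_0$ is diagonalizable on $M_0$, that $\lambda$ is an eigenvalue, and that all eigenvalues lie in $\lambda+\bZ_{\geq0}$. Then $\lambda$ is rational.
\end{enumerate}
\end{Th}
Thus $k$ is rational for every theory whose vertex algebra is quasi-lisse, which is the hypothesis under which $c$ is treated in \cite{rr}. Part (a) uses only ordinary twisted modules, whereas part (b) involves modules which are not ordinary before the twist.

\subsection{Proofs.}
Let $M$ be any positive energy module. The algebra $B$ has a natural filtration such that $\gr B$ is a finitely generated commutative Poisson algebra with finitely many symplectic leaves, and each $\gr U_n$ is a finitely generated module over it (\S\ref{filt}). Fix an irreducible component $Z$ of $\Spec\gr B$. It is the closure of a leaf, so it has even dimension $2d$. Let $m_n$ be the length of $\gr U_n$ at the generic point of $Z$. Note that $m_0>0$.
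\begin{Th}\label{multth}
The series $\sum_nm_nq^{n+h-c/24}$ satisfies a monic modular differential equation of weight $-d$.
\end{Th}
\begin{Th}\label{expth}
If a non-zero series $\chi\in q^\alpha\bZ[[q^{1/N}]]$, $\alpha\in\bC$, satisfies a monic modular differential equation of integer weight, then $\alpha\in\bQ$.
\end{Th}
Theorem \ref{expth} is essentially due to Anderson and Moore (\cite{am}; see also \cite{rr}), who use automorphisms of $\bC$. We include a short proof by reduction modulo $p$, modelled on Katz's proof of the local monodromy theorem (\cite{katz}, \S13).

These two statements imply Theorems \ref{ratth} and \ref{modth}. Indeed, they show that $h-c/24\in\bQ$. Taking $g=1$ and $M=V$ we find that $c\in\bQ$, and Theorem \ref{ratth} follows. Now let $M$ be simple and take $Z$ of maximal dimension, so that $\dim Z$ is the Gelfand-Kirillov dimension of $B$. The multiplicity along $Z$ is an additive function on finitely generated right $B$-modules. It vanishes on $B/bB$ for every regular element $b$, because $bB\cong B$, and hence on all torsion modules. So it is proportional to the length after tensoring with $\Frac B$. Thus $m_n$ is a fixed non-zero multiple of $\rk M_n$, which gives Theorem \ref{modth}.

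The proof of Theorem \ref{multth} has two steps. In \S\ref{sres} we microlocalize $U$ at a general ray of $Z$, using the completions of Rees algebras and the quantum Darboux theorem in the manner of Losev (\cite{es}, Appendix; \cite{lo}). The graded pieces become free of rank $m_n$ over a ring $D$ of formal pseudodifferential operators, and $D$ carries the residue trace of Guillemin and Wodzicki (\cite{gu}, \cite{wo}). For $d>0$ the residue of the identity is zero, so the one-point function of the vacuum gives nothing. However, there are $f,v\in V$ such that the fraction $v/f$ has weight $-d$ and residue $1$. In \S\ref{storus} we invert the field $f$,\footnote{Microlocalizations of vertex algebras go back to \cite{akm}. We need only an elementary construction with infinite matrices.} check that Zhu's recursion still holds, and run the argument of \cite{ak} with $R$ replaced by its localization. The one-point function of $v/f$ is the series in Theorem \ref{multth}.

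\section{The noncommutative residue on a module}\label{sres}
Here we replace $M$ by a module whose graded pieces are free of finite rank over a ring with a trace. The result is Theorem \ref{microth}.

\subsection{Modes on the cylinder.}
Following (\cite{zhu}, \S4.2), put
$$Y[a,u]=Y(e^{uL_0}a,e^u-1)=\sum_na[n]u^{-n-1},\qquad\tilde\omega=\omega-\tfrac c{24}\one.$$
This is a second vertex operator superalgebra structure on $V$. It is isomorphic to the first one by a map commuting with $g$, the parity and $e^{2\pi iL_0}$. In \S\S\ref{sres}--\ref{storus}, the weight $\wt a$, the weight spaces $V_{[w]}$ and the algebra $R$ refer to the second structure. The modes $a_j$ are extended to all $a$ by linearity. We have $\tilde\omega_0=L_0-c/24$ and $(\tilde\omega[0]a)_0=0$.

Let $\psi\in z^{r(a)}\bC[z^{\pm1},(z-1)^{-1}]$, and let $\sum\psi_j^\infty z^j$ and $\sum\psi^0_jz^j$ be its expansions at $\infty$ and at $0$. Given a positive energy module, consider infinite matrices $X=(X_{m,n})$, where $X_{m,n}$ maps the $n$-th graded piece to the $m$-th one. For $X$ of parity $|X|$ set
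\begin{equation}\label{curly}
a\{\psi\}X=\sum_j\psi_j^\infty\,a_jX-(-1)^{|a||X|}\sum_j\psi_j^0\,Xa_j.
\end{equation}
Each entry of the right-hand side is a finite sum. Write $\sY(b)=\sum_jb_j$ and $a[\psi]=\Res_u\psi(e^u)Y[a,u]$. After the substitution $z=e^u$, the Borcherds identity reads
\begin{equation}\label{borch}
a\{\psi\}\sY(b)=\sY(a[\psi]b).
\end{equation}
The case $\psi=z^j$ is the formula for the supercommutator
\begin{equation}\label{comm}
[a_j,b_k]=\sum_{i\geq0}\frac{j^i}{i!}(a[i]b)_{j+k}.
\end{equation}
For $\psi_a=z^{r(a)}/(z-1)$ we have $\psi_a(e^u)=u^{-1}+O(1)$ and
\begin{equation}\label{normal}
a\{\psi_a\}X=\sum_{j\leq0}a_jX+(-1)^{|a||X|}\sum_{j>0}Xa_j.
\end{equation}

\subsection{Filtrations.}\label{filt}
All filtrations are increasing and indexed by $\frac12\bZ$. Let $F_kV$ be the span of the vectors $a^1[n_1]\cdots a^s[n_s]\one$ with $\sum\wt a^i\leq k$ ({\it cf.} \cite{li2}). Since $\wt(a[i]b)\leq\wt a+\wt b-1$ for $i\geq0$, the factors can be reordered modulo $F_{k-1}V$. This gives the following facts.
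\begin{enumerate}[(F1)]
\item The operator $a[n]$ maps $F_kV$ to $F_{k+\wt a}V$, and to $F_{k+\wt a-1}V$ if $n\geq0$.
\item On $V_{[w]}$ the filtration can jump only at $w,w-1,\dots$. We have $F_wV_{[w]}=V_{[w]}$ and $F_{w-1}V_{[w]}=C_2(V)\cap V_{[w]}$.
\item For $k\leq w-1$, the space $F_kV_{[w]}$ is spanned modulo $F_{k-1}V$ by vectors $a[-m]b$ with $m\geq2$ and $b\in F_{k-\wt a}V$.
\end{enumerate}
Similarly, let $F_kU$ be the span of the products $a^1_{j_1}\cdots a^s_{j_s}$ with $\sum\wt a^i\leq k$. This makes $B$ a filtered algebra, and $[F_kB,F_lB]\subset F_{k+l-1}B$ by (\ref{comm}). An operator has {\it order} $\leq k$ if it raises the filtration by at most $k$.

Let $R^\per\subset R$ be the span of the classes of periodic vectors. It is the ring of invariants of a finite group, so it is a finitely generated Poisson algebra. It again has finitely many leaves: inside a leaf of $\Spec R_{\mathrm{red}}$, the locus with a given stabilizer is a symplectic submanifold whose tangent spaces are spanned by Hamiltonian fields of invariant functions. In particular, every Poisson prime of $R^\per$ defines the closure of a leaf (\cite{bg}, \S3).

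\begin{lm}\label{grlm}
\begin{enumerate}[(a)]
\item For $v\in F_kV$ all modes $v_j$ have order $\leq k$ on $U$. For $j>0$ the mode $a_j$ has order $\leq\wt a-1$.
\item Sending $\bar a$ to the symbol of $a_0$ defines a surjection of graded Poisson algebras $R^\per\to\gr B$.
\item Each $\gr U_n$ is a finitely generated $\gr B$-module. For periodic $a$, the symbol of the left action of $a_0$ on $U_n$ is the multiplication by $\bar a$.
\end{enumerate}
\end{lm}
\begin{proof}
For a fixed $b$ we have $a[n]b=a[\psi]b$ whenever $\psi(e^u)$ agrees with $u^n$ to high order. So the first claim in (a) follows from (\ref{borch}) by induction on the length of a monomial. For the second claim, move $a_j$ to the right using (\ref{comm}), until it kills $M_0$.

Let $\sigma(a_j)$ be the operator of degree $\wt a$ induced by $a_j$ on $\gr U$. These operators supercommute and vanish for $j>0$. By (a) and (F2), they depend only on the class $\bar a\in R$. Formulas (\ref{borch}) and (\ref{normal}), together with (F1), give
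$$\sigma\big((a[-1]b)_k\big)=\sum_{k\leq j\leq0}\sigma(a_j)\sigma(b_{k-j}).$$
For $k=0$ this shows that $\bar a\mapsto\sigma(a_0)$ is multiplicative, and that every even product of symbols of zero modes is the symbol of the zero mode of a periodic vector. Together with (\ref{comm}), this proves (b).

The same formula shows that $\gr U$ is spanned by monomials in the $\sigma(a_j)$, $j\leq0$, where $a$ runs over a finite set of generators of $R$. In a given degree $n$, only finitely many monomials contain no zero mode of an even generator. Finally, an even zero mode commutes with all modes up to lower order, so its left and right actions on $\gr U$ agree. This proves (c).
\end{proof}

\subsection{Microlocalization.}
Recall that $Z$ is a component of $\Spec\gr B$ of dimension $2d$, and that $m_n$ is the multiplicity of $\gr U_n$ along $Z$.
\begin{Th}\label{microth}
There exist a complete filtered $\bC$-algebra $D$, a linear form $\Res:D\to\bC$, and a positive energy module $\cM$ of lowest weight $h$ with the following properties.
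\begin{enumerate}[(a)]
\item The form $\Res$ vanishes on commutators and on $F_kD$ for $k<-d$.
\item We have $\cM_n=D^{m_n}$, with a basis of vectors of definite parity, and the modes act by matrices over $D$. For $v\in F_kV$ the entries of $v_j$ lie in $F_kD$. For $j>0$ the entries of $a_j$ lie in $F_{\wt a-1}D$.
\item There are periodic vectors $f$ and $v$, of weights $\Delta$ and $\Delta-d$, such that $f_0$ is invertible on every $\cM_n$, the entries of $f_0^{-1}$ lie in $F_{-\Delta}D$, and
$$\Tr(f_0^{-1}v_0\,|\,\cM_n)=m_n.$$
Here $\Tr$ denotes the residue of the sum of the diagonal entries.\footnote{This is the trace and not the supertrace.}
\end{enumerate}
\end{Th}
If $d=0$, then $Z$ is the vertex of the cone $\Spec\gr B$ and $m_n=\dim U_n$. We take $D=\bC((y^{-1/2}))$ with $y$ of order $1$, the constant term for $\Res$, $\cM=U\otimes D$ with the tensor product filtration, and $f=v=\one$. For the rest of this section we assume that $d>0$.

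\subsection{Darboux coordinates.}
Choose a homogeneous element $\rho\in\gr B$ of positive degree which is not identically zero on $Z$. Choose also rational functions $s_1,\dots,s_{2d-1}$ of degree $0$ on $Z$ which form with $\rho$ a transcendence basis. Let $\zeta$ be a general point of $Z$ with $\rho(\zeta)=1$. It lies in the open leaf of $Z$ and on no other component. After subtracting constants from the $s_i$, the functions $\rho-1,s_1,\dots,s_{2d-1}$ are local coordinates at $\zeta$.

Let $B_\hbar=\bigoplus_k\hbar^kF_kB$ be the Rees algebra, so that $B_\hbar/\hbar^{1/2}=\gr B$. Let $\cB$ be its completion at the maximal ideal of $\zeta$, and let $\fm$ be the maximal ideal of $\cB$. The ideal of $\zeta$ is generated by a centralizing sequence, so it has the Artin-Rees property (\cite{mr}, \S4.2). Therefore $\hbar^{1/2}$ is not a zero divisor in $\cB$, the algebra $\cB$ is $\hbar$-adically complete, and $\cB/\hbar^{1/2}$ is the completed local ring $\hat\cO$ of $\gr B$ at $\zeta$. The bracket $\{a,b\}=\hbar^{-1}[a,b]$ and the grading derivation $\eu$ extend to $\cB$ by continuity. Put $\cB^k=\ker(\eu-k)$.

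Let $O$ be the completed local ring at $\zeta$ of the slice $\{\rho=1\}\subset\Spec\gr B$. The action map $\mathbb G_m\times\{\rho=1\}\to\Spec\gr B$ is \'etale. Hence $\hat\cO=O[[\log\rho]]$, and $\eu-k$ is surjective on $\hat\cO$ with kernel $O\pi^{2k}$, where $\pi$ is a root of $\rho$ of degree $\frac12$. By successive approximation, $\eu-k$ is also surjective on $\cB$. It follows that
$$\hat B=\bigcup_k\hbar^{-k}\cB^k\subset\cB[\hbar^{-1}]$$
is a complete filtered algebra with $\gr\hat B=O[\pi^{\pm1}]$. There is a filtered homomorphism $B\to\hat B$, and $\gr\hat B$ is flat over $\gr B$. If $\fp\subset\gr B$ is the ideal of $Z$, then $\fp\gr\hat B$ is nilpotent and
\begin{equation}\label{red}
\gr\hat B/\fp\gr\hat B=\bC[[s_1,\dots,s_{2d-1}]][\pi^{\pm1}].
\end{equation}
By the {\it differential} of an element of $\cB$ we mean the differential at $\zeta$ of its restriction to $Z$.

\begin{lm}\label{darb}
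There exist $x_1,\dots,x_d\in\cB^0\cap\fm$, a unit $y_1\in\cB^1$, and $y_2,\dots,y_d\in\cB^1\cap\fm$ such that
$$\{y_i,x_j\}=\delta_{ij},\qquad\{x_i,x_j\}=\{y_i,y_j\}=0.$$
\end{lm}
\begin{proof}
Let $H\subset T^*_\zeta Z$ be the annihilator of the Euler vector. Every covector in $H$ is the differential of an element of $\cB^0\cap\fm$, and also of an element of $\cB^1\cap\fm$. Every other covector is the differential of a unit in $\cB^1$. Any hyperplane in a symplectic vector space is spanned by all but one of the vectors of a symplectic basis. So we can find elements $x'_i,y'_i$ of the required kind which satisfy the relations modulo $\fm$.

We correct them for $i=d,d-1,\dots,1$ without changing their differentials. At the $i$-th step we may assume that the elements with indices $\leq i$ lie in the centralizer $\cC$ of the pairs already constructed. Put $y_i=y'_i$, $\partial=\{y_i,\cdot\}$ and $w=\partial x'_i\in1+\fm$. For $e\in\cC\cap\cB^k$, the element
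$$b=\sum_{l\geq0}\frac{(-1)^l}{(l+1)!}\,(x'_i)^{l+1}(w^{-1}\partial)^l(w^{-1}e)$$
lies in $\cC\cap\cB^k$ and satisfies $\partial b\equiv e$ modulo $\hbar^{1/2}$. Start with $e=1$, apply the same formula to the error divided by $\hbar^{1/2}$, and so on. In the limit we obtain $x_i\in\cC\cap\cB^0\cap\fm$ with $\partial x_i=1$ and with the same differential as $x'_i$.

If $i>1$, put $\partial'=\{\cdot,x_i\}$ and apply to the remaining elements the two operators
$$b\mapsto\sum_l\frac{(-1)^l}{l!}x_i^l\,\partial^lb,\qquad b\mapsto\sum_l\frac{(-1)^l}{l!}y_i^l\,(\partial')^lb,$$
one after the other. The series converge because $x_i,y_i\in\fm$, and they preserve $\cC$ and the degrees. The results are killed by $\partial$ and $\partial'$. Their values at $\zeta$ and their differentials are unchanged, since $\partial b,\partial'b\in\fm$ for the elements in question.
\end{proof}

\subsection{Proof of Theorem \ref{microth}.}
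Regard $x_i,y_i$ first as commuting variables of degrees $0$ and $1$, and put $t=(x_1,\dots,x_d,y_2/y_1,\dots,y_d/y_1)$. Let $K_0$ be the fraction field of $\bC[[t]]$. Consider the rings of formal symbols
$$\cE=\bC[[t]]((y_1^{-1/2}))\ \subset\ D=K_0((y_1^{-1/2})),\qquad a\circ b=\sum_\nu\frac1{\nu!}\,\partial_y^\nu a\cdot\partial_x^\nu b,$$
filtered by the degree. Then $K=\gr D=K_0[y_1^{\pm1/2}]$ is a graded field.

The unit $y_1\in\cB^1$ has a square root in $\cB^{1/2}$, given by a power series in $y_1-y_1(\zeta)$. Send a monomial $x^\mu y^\nu$ to the ordered product $x^\mu(\hbar^{-1}y)^\nu\in\hat B$. By Lemma \ref{darb} this map is multiplicative on monomials, and by continuity it extends to a filtered homomorphism $\cE\to\hat B$. The differentials of the coordinates $t$ form a basis of $H$. Hence $\gr\cE$ maps isomorphically onto the ring (\ref{red}), and $\gr\hat B$ is finite over $\gr\cE$. In particular, we obtain an embedding $\gr B/\fp\subset K$.

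{\it The residue.} The volume form $\Omega=dx_1\wedge dy_1\wedge\dots\wedge dx_d\wedge dy_d$ is a constant multiple of the top power of the algebraic symplectic form of $Z$. Therefore
$$\Omega=\delta\cdot\frac{d\rho}{\rho}\wedge\frac{ds_1}{s_1}\wedge\dots\wedge\frac{ds_{2d-1}}{s_{2d-1}},$$
where $\delta$ is a {\it rational} function on $Z$, homogeneous of degree $d$. Embed $K$ in $\bC((s_1))\cdots((s_{2d-1}))[\pi^{\pm1}]$. For $a\in K$ let $\Res a$ be the constant term of $a\delta$. It vanishes on homogeneous elements of degree other than $-d$, so it extends to $D$, and $\Res\delta^{-1}=1$.

The vector fields $\partial_{x_i}$ and $\partial_{y_i}$ preserve $\Omega$. Thus $\partial_{x_i}(a)\Omega$ and $\partial_{y_i}(a)\Omega$ are exact, and $\Res$ kills all derivatives. Integrating by parts we find
$$\Res(\partial_y^\nu a\cdot\partial_x^\nu b)=\Res(\partial_y^\nu b\cdot\partial_x^\nu a).$$
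Only finitely many $\nu$ contribute to $\Res(a\circ b)$, so this proves (a).

{\it The module.} We use a standard fact. Let $\Lambda'\to\Lambda''$ be a homomorphism of complete filtered rings, with $\gr\Lambda'$ commutative Noetherian and $\gr\Lambda''$ flat over it. Let $P$ be a complete filtered right $\Lambda'$-module with $\gr P$ finitely generated. Then $P\otimes_{\Lambda'}\Lambda''$ is complete for the tensor product filtration, and its associated graded is $\gr P\otimes\gr\Lambda''$.\footnote{Lift the first three terms of a graded free resolution of $\gr P$ to a strict resolution of $P$. After tensoring with $\Lambda''$, the associated graded complex is exact in the middle. By completeness, the last map of the complex is strict.} Apply this to $B\to\hat B$ and then to $\cE\to D$, and put
$$\cM_n=U_n\otimes_B\hat B\otimes_\cE D.$$
The sum $\cM=\bigoplus\cM_n$ is a positive energy module of lowest weight $h$ with a commuting right action of $D$, and
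$$\gr\cM_n=\gr U_n\otimes_{\gr B}\Gamma,\qquad\Gamma=\gr\hat B\otimes_{\gr\cE}K.$$
The algebra $\Gamma$ is flat over $\gr B$, the ideal $\fp\Gamma$ is nilpotent, and $\Gamma/\fp\Gamma=K$. Filter $\gr U_n$ with quotients $\gr B/\fp'$, where the $\fp'$ are graded primes. The prime $\fp$ occurs $m_n$ times and contributes $K$ each time. Any other $\fp'$ contains a homogeneous element outside $\fp$, which is a unit in $\Gamma$, so it contributes nothing. Hence $\gr\cM_n$ has a $K$-basis of $m_n$ vectors of degree $0$ and of definite parity. Lifting it, we identify $\cM_n$ with $D^{m_n}$ as a filtered module. Now (b) follows from Lemma \ref{grlm}(a).

By Lemma \ref{grlm}(b) we can write $\delta^{-1}=\bar v/\bar f$ on $Z$, where $f,v$ are periodic, $\bar f|_Z\ne0$, and $\wt v=\wt f-d$. By Lemma \ref{grlm}(c), the symbols of $f_0$ and $v_0$ on $\cM_n$ are the multiplications by the images of $\bar f$ and $\bar v$ in $\Gamma$. The first of these is a unit, so $f_0$ is invertible and its inverse has order $\leq-\wt f$. The operator $f_0^{-1}v_0$ has order $\leq-d$, and its symbol is $\delta^{-1}$ plus a nilpotent operator. Its trace is therefore $m_n\Res\delta^{-1}=m_n$. This proves (c). \qed

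\section{Trace functions on the torus}\label{storus}
We now fix the data $D,\cM,f,v,\Delta$ of Theorem \ref{microth}, construct the field $v/f$, and prove Theorem \ref{multth}.

\subsection{Inverting a field.}
Let $F_k\sH$ be the space of matrices $X=(X_{m,n})$, $X_{m,n}\in\Hom_D(\cM_n,\cM_m)$, all of whose entries lie in $F_kD$. The union $\sH$ of these spaces is complete, and $\sY(F_kV)\subset F_k\sH$. The operator $a\{\psi\}$ of (\ref{curly}) acts on $\sH$ and has order $\leq\wt a$. Left and right multiplications commute, so (\ref{comm}) gives, for periodic $a$,
\begin{equation}\label{comm2}
\big[a\{\psi\},b\{\psi'\}\big]=\sum_{i\geq0}\frac1{i!}\,(a[i]b)\{\psi^{(i)}\psi'\},\qquad\psi^{(i)}=\Big(z\frac{d}{dz}\Big)^i\psi.
\end{equation}
Put $\Phi=f\{\psi_f\}$. By (\ref{normal}),
\begin{equation}\label{Phi}
(\Phi X)_{m,n}=f_0X_{m,n}+\sum_{j>0}\big(f_{-j}X_{m-j,n}+X_{m,n-j}f_j\big).
\end{equation}
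Solving by induction on $m+n$, we see that $\Phi$ is invertible on $\sH$ and that $\Phi^{-1}$ has order $\leq-\Delta$.

Let $\sW_k\subset F_k\sH$ be the set of sums of series
\begin{equation}\label{series}
\sum_\nu\Phi^{-e_\nu}\sY(b_\nu),\qquad e_\nu\geq0,\quad b_\nu\in F_{k_\nu+e_\nu\Delta}V,\quad k_\nu\leq k,\quad k_\nu\to-\infty,
\end{equation}
and let $\sW=\bigcup\sW_k$. A series with terms in $\sW_{k_\nu}$, where $k_\nu\leq k$ and $k_\nu\to-\infty$, has its sum in $\sW_k$. By (\ref{borch}), $\Phi$ maps $\sW_k$ bijectively onto $\sW_{k+\Delta}$.

\begin{lm}\label{Wlm}
\begin{enumerate}[(a)]
\item The operator $a\{\psi\}$ maps $\sW_k$ to $\sW_{k+\wt a}$, and to $\sW_{k+\wt a-1}$ if $\psi$ is regular at $z=1$.
\item Given $a$, $X\in\sW$ and $l$, we have $a\{\psi\}X\in\sW_l$ for all $\psi$ vanishing to sufficiently high order at $z=1$.
\end{enumerate}
\end{lm}
\begin{proof}
Put $T=a\{\psi\}$. By (\ref{comm2}), $(\ad\Phi)^iT$ is a finite sum of operators $b\{\psi'\}$ with $\wt b\leq\wt a+i(\Delta-1)$. The vectors $b$ lie in a finite set independent of $\psi$, and the order of vanishing of $\psi'$ at $1$ is at least that of $\psi$ minus a constant depending on $a$ and $i$. Iterating the identity $T\Phi^{-1}=\Phi^{-1}T+\Phi^{-1}[\Phi,T]\Phi^{-1}$, we obtain the convergent expansion
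\begin{equation}\label{ore}
T\Phi^{-e}=\sum_{i\geq0}\binom{e+i-1}{i}\Phi^{-e-i}\,(\ad\Phi)^iT.
\end{equation}
Apply it to $\sY(b)$ with $b\in F_{k+e\Delta}V$. By (\ref{borch}) and (F1), the $i$-th term lies in $\sW_{k+\wt a-i}$. If $\psi$ is regular at $1$, the term with $i=0$ lies in $\sW_{k+\wt a-1}$. If $\psi$ vanishes to high order, any given finite number of terms are zero. Both claims follow by applying this to each term of (\ref{series}).
\end{proof}

By part (b), the operators $a\{\psi\}$ on $\sW$ extend by continuity to all $\psi\in\bC((u))$, where $z=e^u$. Formulas (\ref{borch}) and (\ref{comm2}) and Lemma \ref{Wlm} remain valid. We write $a[n]=a\{u^n\}$; this agrees with the earlier notation on $\sY(V)$.

Put $\ff=f[-1]$. The difference $\ff-\Phi$ maps $\sW_k$ to $\sW_{k+\Delta-1}$. By the geometric series, $\ff$ is also a bijection $\sW_k\to\sW_{k+\Delta}$, and $\ff^{-1}-\Phi^{-1}$ maps $\sW_{k+\Delta}$ to $\sW_{k-1}$. Formula (\ref{ore}) holds on $\sW$ with $\ff$ in place of $\Phi$, by the same proof. The advantage of $\ff$ is that it is homogeneous.

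Let $W_{w,k}\subset\sW_k$ be the set of sums of series (\ref{series}) with $\Phi$ replaced by $\ff$ and with $\wt b_\nu=w+e_\nu\Delta$. By (F2) the space $W_w=W_{w,w}$ contains all the $W_{w,k}$.

\begin{lm}\label{homlm}
\begin{enumerate}[(a)]
\item The operator $a[n]$ maps $W_{w,k}$ to $W_{w',k+\wt a}$, where $w'=w+\wt a-n-1$. If $b\in F_{k+e\Delta}V_{[w+e\Delta]}$, then
$$a[n]\,\ff^{-e}\sY(b)\equiv\ff^{-e}\sY(a[n]b)\pmod{W_{w',k+\wt a-1}}.$$
\item The operator $\tilde\omega[1]$ acts on $W_w$ as multiplication by $w$.
\item Sending $\bar b/\bar f^e$ to $\ff^{-e}\sY(b)$ defines a linear map from the degree $w$ part of $R^\per[\bar f^{-1}]$ to $W_w/W_{w,w-1}$. For periodic $a$, these maps intertwine $\{\bar a,\cdot\}$ with $a[0]$.
\end{enumerate}
\end{lm}
\begin{proof}
By (\ref{comm2}), $(\ad\ff)^i(a[n])$ is a sum of operators $a'[n']$ with $\wt a'\leq\wt a+i(\Delta-1)$, each of which raises the weight by $\wt a-n-1+i\Delta$. So (a) follows from (\ref{ore}).

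For (b), formula (\ref{comm2}) gives $[\tilde\omega[1],\ff]=(\tilde\omega[0]f)[0]+\Delta\ff$. The first term is the commutator with $(\tilde\omega[0]f)_0=0$.

The map in (c) is well defined by (F2) and the equality $\ff^{-e}\sY(b)=\ff^{-e-1}\sY(f[-1]b)$. We have $[a[0],\ff]=(a[0]f)[-1]$. Hence the terms $i=0,1$ of (\ref{ore}) for $T=a[0]$ correspond to
$$\frac{\{\bar a,\bar b\}}{\bar f^e}-e\,\frac{\{\bar a,\bar f\}\,\bar b}{\bar f^{e+1}}=\Big\{\bar a,\frac{\bar b}{\bar f^e}\Big\}.$$
The terms with $i\geq2$ lie in $W_{w',w'-1}$, where $w'=w+\wt a-1$.
\end{proof}

\subsection{Zhu's recursion.}
For $X\in\sH$ define
$$S(X)=\sum_n\Tr(X_{n,n})\,q^{n+h-c/24}.$$
This functional vanishes on $F_k\sH$ for $k<-d$. It also vanishes on $\ff^{-e}\sY(b)$ if $b$ is not periodic, because such a matrix is either odd or has no diagonal blocks. Let
$$G_k=-\frac{B_k}{k!}+\frac2{(k-1)!}\sum_{n\geq1}\sigma_{k-1}(n)q^n,\qquad k=2,4,\dots,$$
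be the Eisenstein series; thus $G_2=-E_2/12$ and $G_k\in A_k$ for $k\geq4$. The next lemma is the analogue of (\cite{zhu}, Prop. 4.3.5 and 4.3.6). All the sums in it are finite, by Lemma \ref{Wlm}(b).

\begin{lm}\label{ward}
Let $X\in\sW$ have the same parity as $a$.
\begin{enumerate}[(a)]
\item If $a$ is periodic, then $S(a[0]X)=0$ and
$$S(a_0X)=S(a[-1]X)-\sum_{k=2,4,\dots}G_k\,S(a[k-1]X).$$
\item For any $a$ and any $m\geq2$ we have $S(a[-m]X)\in\sum_{i\geq0}A_{m+i}\,S(a[i]X)$.
\end{enumerate}
\end{lm}
\begin{proof}
Put $\epsilon=(-1)^{|a|}$. Since $\Tr$ is cyclic, $S(Xa_j)=q^jS(a_jX)$. Therefore
\begin{equation}\label{cyc}
S(a\{\psi\}X)=\sum_j\big(\psi_j^\infty-\epsilon q^j\psi_j^0\big)S(a_jX).
\end{equation}
Both $S(a_jX)$ and $q^jS(a_jX)$ lie in $q^{h-c/24}\bC[[q^{1/N}]]$. So (\ref{cyc}) remains valid when $\psi$ is a power series in $q^{1/N}$ with coefficients in $z^{r(a)}\bC[z^{\pm1},(z-1)^{-1}]$. For periodic $a$ and $\psi=1$ it gives $S(a[0]X)=0$.

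Now consider the series
$$P=\frac{z^{r(a)}}{z-1}+\sum_{j\in r(a)+\bZ}c_jz^j,\qquad
c_j=\frac{\epsilon q^j}{\epsilon q^j-1}\ \ (j>0),\quad c_0=-\frac12,\quad c_j=\frac1{\epsilon q^j-1}\ \ (j<0).$$
Its coefficients satisfy $P_j^\infty=\epsilon q^jP_j^0$, with one exception: if $a$ is periodic, then $P_0^\infty-P_0^0=1$. Hence $S(a\{P^{(i)}\}X)=0$ for $i\geq1$, and $S(a\{P\}X)=S(a_0X)$ for periodic $a$.

The function $P$ is the (twisted) Weierstrass function. Its expansion at $u=0$ is
$$P=u^{-1}-\sum_{k\geq1}G^a_ku^{k-1}.$$
For periodic $a$ we have $G_k^a=G_k$ if $k$ is even and $G^a_k=0$ if $k$ is odd. Otherwise $G^a_k$ is a twisted Eisenstein series, and it belongs to $A_k$ for all $k\geq2$ (\cite{dlm}, \S4). Expanding $P$ gives (a), and expanding $P^{(m-1)}$ gives (b). The only coefficient that is not modular is $G_2$. In (b) it multiplies $S(a[0]X)$ with $a$ periodic, and this is zero.
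\end{proof}

\subsection{Proof of Theorem \ref{multth}.}
We use the theorem of Etingof and Schedler (\cite{es}; see also \cite{ak}, \S2): {\it if $Q$ is a finitely generated Poisson algebra over $\bC$ whose spectrum has finitely many symplectic leaves, then $Q/\{Q,Q\}$ is finite-dimensional.} It applies to $Q=R^\per[\bar f^{-1}]$. By the Leibniz rule, $\{Q,Q\}=\{R^\per,Q\}$. Choose homogeneous fractions spanning $Q/\{Q,Q\}$, let $X_i\in W_{w_i}$ be the corresponding elements $\ff^{-e}\sY(b)$, and put
$$\cS_w=\sum_iA_{w-w_i}\,S(X_i).$$
The external direct sum $\cS=\bigoplus_w\cS_w$ is a finitely generated graded $A$-module.

We claim that $S(W_{w,k})\subset\cS_w$ for all $w$ and $k\in w-\bZ_{\geq0}$. If $w<-d$ or $k<-d$, then $S$ vanishes on $W_{w,k}$. So we can argue by induction on $w$ and, for a fixed $w$, by induction on $k$. It is enough to consider $X=\ff^{-e}\sY(b)$ with $b$ periodic, and to work modulo $W_{w,k-1}$.

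Suppose that $k\leq w-1$. By (F3) and Lemma \ref{homlm}(a), $X$ is congruent to a sum of elements $a[-m]X'$, where $m\geq2$, $X'\in W_{w-\wt a-m+1}$ and $|X'|=|a|$. By Lemma \ref{ward}(b),
$$S(a[-m]X')\in\sum_{i\geq0}A_{m+i}\,S(W_{w-m-i})\subset\cS_w.$$
Suppose that $k=w$. By Lemma \ref{homlm}(c), $X$ is congruent to a linear combination of the $X_i$ of weight $w$ and of elements $a[0]X'$ with $a$ periodic and $X'$ even. The latter are killed by $S$. The claim follows.

Next, apply Lemma \ref{ward}(a) to $a=\tilde\omega$ and an even element $X\in W_w$. We have $S(\tilde\omega_0X)=q\frac d{dq}S(X)$ and $\tilde\omega[1]X=wX$. Therefore
$$\vartheta S(X)=S(\tilde\omega[-1]X)-\sum_{k=4,6,\dots}G_k\,S(\tilde\omega[k-1]X)\ \in\ \cS_{w+2}.$$
Thus $\cS$ is stable under $\vartheta$. The ring $A$ is Noetherian, so for any $\chi\in\cS_w$ the submodule generated by $\chi,\vartheta\chi,\vartheta^2\chi,\dots$ is finitely generated. This gives an equation (\ref{mlde}) of weight $w$.

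It remains to compute $\chi=S(\ff^{-1}\sY(v))\in\cS_{-d}$. Put $X=\Phi^{-1}\sY(v)\in F_{-d}\sH$. It differs from $\ff^{-1}\sY(v)$ by an element of $\sW_{-d-1}$, so $\chi=S(X)$. Positive modes have lower order, by Theorem \ref{microth}(b). Hence (\ref{Phi}) gives
$$f_0X_{m,n}+\sum_{j>0}f_{-j}X_{m-j,n}\equiv v_{n-m}\pmod{F_{\Delta-d-1}D}.$$
For $m<n$ the right-hand side is congruent to $0$. By induction on $m$, the entries of $X_{m,n}$ then lie in $F_{-d-1}D$. Taking $m=n$, we find $X_{n,n}\equiv f_0^{-1}v_0$ modulo $F_{-d-1}D$. By Theorem \ref{microth}(c),
$$\chi=\sum_nm_nq^{n+h-c/24}.$$
This completes the proof. \qed

\section{The local monodromy theorem}\label{smon}
This last section contains the proof of Theorem \ref{expth}, a sharper form of Theorem \ref{ratth}, and the proof of Theorem \ref{levth}.

\subsection{Proof of Theorem \ref{expth}.}
We need two classical facts. The first is that the $p$-curvature $\Psi(\partial)=\nabla_\partial^p-\nabla_{\partial^p}$ of a connection in characteristic $p$ is a linear operator, and that $\Psi(\mu\partial)=\mu^p\Psi(\partial)$ (\cite{katz}, \S5). The second is Igusa's theorem (\cite{km}, \S12.4): on the modular curve of level $N\geq3$ in characteristic $p\nmid6N$, the Hasse invariant $E_{p-1}$ has $q$-expansion $1$, and it has zeros, all of which are simple.

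We may assume that $N\geq3$. Multiplying $\chi$ by an even power of $\eta$ changes $\alpha$ by a rational number and reduces us to the case of weight $0$. Put $\mu=E_6/E_4$ and $\theta=q\frac d{dq}$. Then $\partial=\mu^{-1}\theta=-j\frac d{dj}$ is a derivation of the field of modular functions. Equation (\ref{mlde}) says that the vector $(\chi,\partial\chi,\dots,\partial^{\ell-1}\chi)=q^\alpha s$ is horizontal for a connection $\nabla_\partial=\partial+C$, where $C$ is an $\ell\times\ell$ matrix of modular functions of level $N$. In other words,
$$\nabla_\theta s=-\alpha s.$$

Choose a finitely generated subring $\Lambda\subset\bC$ containing $\alpha$ and the $N$-th roots of unity, over which $C$ is defined, with the $q$-expansions of its entries in $\Lambda((q^{1/N}))$. We also invert in $\Lambda$ the leading coefficient of $\chi$ and all primes $p$ with $p\mid6N$ or $p\leq2\ell+1$. Then $s\in\Lambda[[q^{1/N}]]^\ell$.

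Reduce modulo a maximal ideal of $\Lambda$, with residue field $\bF$ of characteristic $p$. Let $L\subset\bF((q^{1/N}))$ be the function field of the modular curve over $\bF$. The reduction of $s$ is not zero, and $\theta^p=\theta$. Hence
$$\mu^p\,\Psi(\partial)s=\Psi(\theta)s=(\alpha-\alpha^p)s.$$
The matrix $\Psi(\partial)$ has entries in $L$. If $\alpha^p\neq\alpha$ in $\bF$, it follows that $\mu^p$ has degree at most $\ell$ over $L$.

On the other hand, $\mu^{(p-1)/2}$ is the $q$-expansion of the function $(E_6/E_4)^{(p-1)/2}/E_{p-1}\in L$. At a zero of $E_{p-1}$ its valuation is congruent to $-1$ modulo $(p-1)/2$. So $L(\mu^p)=L(\mu)$ has degree $(p-1)/2>\ell$ over $L$, a contradiction.

Thus $\alpha$ reduces to an element of the prime field at every maximal ideal of $\Lambda$. This forces $\alpha$ to be algebraic, and then rational by the Chebotarev density theorem. \qed

\subsection{Quasi-unipotence.}\label{qu}
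Call a $\bZ/2$-graded weak $g$-twisted module $M=\bigoplus_{n\in\frac1N\bZ_{\geq0}}M_n$ {\it graded} if $a_jM_n\subset M_{n-j}$ for all $a$, $j$ and $n$. No condition is imposed on $L_0$.
\begin{Th}\label{quth}
There is a non-zero polynomial $Q$ with rational roots, depending only on $V$ and $g$, such that $Q(L_0)M_0=0$ for every graded module $M$. Consequently, $L_0$ acts locally finitely on every graded module, and for some integer $N'>0$ independent of $M$ the operator $e^{2\pi iN'L_0}$ is locally unipotent.
\end{Th}
\begin{proof}
Define $U$ and $B$ for $M$ as in \S\ref{goldie}. The operator $L_0$ gives a central element $\lambda\in B$, and $L_0$ acts on $U_n$ as right multiplication by $\lambda+n$. If $\lambda-h$ is not invertible in $B$, then $U/U(\lambda-h)$ is a positive energy module of lowest weight $h$. So $h\in\bQ$ by Theorem \ref{ratth}.

If $\lambda$ were transcendental, the elements $(\lambda-h)^{-1}$, $h\notin\bQ$, would be linearly independent. This is impossible, because $B$ has countable dimension. So $\lambda$ is algebraic, and the roots of its minimal polynomial are rational. The class of graded modules is closed under direct sums and change of parity. Therefore a single polynomial $Q$ works for all of them.

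Apply this to the quotient of $M$ by the submodule generated by the $M_{n'}$ with $n'<n$. By induction on $n$, the space $M_n$ is killed by $\prod_mQ(L_0-m)$, where $m$ runs over $\frac1N\bZ\cap[0,n]$. We can take for $N'$ a common denominator of $\frac1N$ and the roots of $Q$.
\end{proof}

\subsection{Proof of Theorem \ref{levth}.}
We use Li's spectral flow (\cite{li1}). For $\varepsilon\in\bQ$, it turns an untwisted module into a module on the same space, twisted by a power of the finite order automorphism $e^{2\pi i\varepsilon J_0}$. The new conformal vector acts with zero mode
$$L_0^\varepsilon=L_0+\varepsilon J_0+\tfrac12\varepsilon^2\kappa.$$

Let $M$ be as in (b). We may assume that it is generated by $M_0$. As in the proof of Lemma \ref{grlm}, $M$ is spanned by products of negative modes of finitely many $J_0$-eigenvectors in $V$ applied to $M_0$. Hence there is a constant $C>0$ such that the eigenvalues of $J_0$ on $M_n$ have the form $\lambda+i$, with $i\in\bZ$ and $i\geq-Cn$.

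For rational $\varepsilon$ with $0<\varepsilon<1/C$, the operator $L_0^\varepsilon$ is therefore diagonalizable, with eigenvalues in $h_\varepsilon+\bQ_{\geq0}$, where
$$h_\varepsilon=h+\varepsilon\lambda+\tfrac12\varepsilon^2\kappa.$$
The eigenvalue $h_\varepsilon$ occurs, and its eigenspace generates a twisted positive energy module. By Theorem \ref{ratth}, $h_\varepsilon$ is rational. Since this holds for three different values of $\varepsilon$, both $\lambda$ and $\kappa$ are rational. This proves (b), and the case $M=V$ proves the first claim of (a).

Finally, let $\mathfrak g$ be a simple Lie algebra in the even part of $V_1$. The map $L_1:\mathfrak g\to V_0=\bC$ is $\mathfrak g$-equivariant, so it is zero. A coroot $J\in\mathfrak g$ acts diagonalizably with integer eigenvalues on the finite-dimensional spaces $V_\Delta$. For this $J$, the number $\kappa$ is a non-zero rational multiple of the level of $\mathfrak g$. \qed

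\end{document}
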